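\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\bQ}{\bar Q}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\title{Fluctuations of the anchored Toom interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The anchored Toom interface is a spin exchange process on the half-line, introduced by Derrida, Lebowitz, Speer and Spohn in 1991. Its stationary law has no known explicit form. Under this law, the sum of the first $L$ spins is conjectured to have variance of order $L^{2/3}$ when the dynamics is biased and $L^{1/2}(\log L)^{1/4}$ when it is unbiased. The best previous bound was $O(L)$. We prove the first prediction up to constants and the second up to powers of $\log\log L$. The proof compares the interface with one driven by a random walk boundary condition. It uses a multi-scale covariance estimate, time reversal and the FKG inequality.
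\end{abstract}

\tableofcontents

\section{Introduction and main results}

A one-dimensional random interface whose velocity depends nonlinearly on its slope is expected to lie in the Kardar--Parisi--Zhang (KPZ) class. If a symmetry removes the quadratic term of the velocity, the cubic term is marginal, and one expects diffusive exponents with a logarithmic correction. The low-noise phase boundary of Toom's cellular automaton is a classical model in which both regimes should occur.

Derrida, Lebowitz, Speer and Spohn \cite{DLSS} describe this boundary by spins $\sigma_x=\pm1$, $x\ge1$. At rate $\lambda_\pm$, each $\pm$ spin is exchanged with the first opposite spin to its right. The displacement of the interface at distance $L$ from its anchor is $\cM_L=\sigma_1+\dots+\sigma_L$. The conjecture arising from \cite{DLSS,DS,PBMH}, in the form recorded in \cite{CDK}, is that in the stationary state
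\begin{equation}\label{conj}
\Var\cM_L\asymp L^{2/3}\quad(\lambda_+\ne\lambda_-),\qquad
\Var\cM_L\asymp L^{1/2}(\log L)^{1/4}\quad(\lambda_+=\lambda_-).
\end{equation}

\subsection{Our contribution and related literature}

We establish all three exponents in \eqref{conj}, including the power of the logarithm.

In the biased case, Barkema, Ferrari, Lebowitz and Spohn \cite{BFLS} give numerical evidence for Tracy--Widom fluctuations. The rigorous study of the model was begun by Crawford, De Roeck and Kozma \cite{CDK}. They bound the mixing time, prove that the stationary law is asymptotically Bernoulli far from the anchor, and report the estimate $\Var\cM_L=O(L)$. We know of no later improvement.

The unbiased model sits at an inflection point of its flux. For finite-range lattice gases in equilibrium at such a point, Quastel and Valk\'o \cite{QV} show that the diffusivity lies between $\log\log t$ and $\log t$ in the sense of Laplace transforms. The predicted order is $(\log t)^{1/2}$. Sharp logarithmic corrections are known for several two-dimensional systems in equilibrium; see \cite{CMT,Mou} and the references there. These works start from a product or Gaussian stationary law, which the anchored interface lacks.

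Parts of our argument resemble the work of Basu and Shen \cite{BS} on time correlations in the inverse-gamma polymer. Their idea is that, when the initial condition is a random walk, the covariance of an early observable with a late height is produced by that walk, inside the window from which the late height draws its value. They bound this covariance above by a sum over spatial scales. They bound it below with an event of positive probability and the FKG inequality. In the stationary model they also combine FKG with time reversal.

We replace the anchor by a random walk. Bounding the covariance of the instantaneous current with a late height gives a differential inequality for the width of the corresponding window. This plays the role of the moderate deviation estimates used as input in \cite{BS}. For the lower bounds, we combine time reversal with FKG, as in \cite{BS}. We use time reversal to show that a rigid anchored interface would force the dynamics to conserve the local extrema of the walk. We then rule this out using FKG. The logarithmic lower bound also requires an entropy argument for the flow of second class particles.

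Several other ingredients have precedents. The identity \eqref{var} is familiar from exclusion and deposition models \cite{BaSe}, and a formula for the derivative of the second class particle's variance appears for exclusion in \cite{QVnote}. The doubling of blocks in Section \ref{s:proofs} is modelled on \cite{GJ}. Testing the current against a polynomial in the conserved density is in the spirit of \cite{Doy}. Discarding gradients and then applying a spectral gap comes from Varadhan's nongradient method; see \cite{KL}.

\subsection{The model}

Fix $\lambda_\pm>0$ and rescale time so that $\lambda_+\lambda_-=1$. Put $\eta_x=(1+\sigma_x)/2$ and call $x$ occupied if $\eta_x=1$. Each site has independent Poisson clocks of types $+$ and $-$, with rates $\lambda_+$ and $\lambda_-$.

When the $+$ clock rings at an occupied site, the site is emptied and sends a $+$ \emph{signal} to the right. The signal passes instantly through occupied sites and fills the first empty one. The $-$ clocks and $-$ signals act in the same way, with occupied and empty interchanged.

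In the \emph{anchored} process no signal enters site $1$. Its restriction to $\{1,\dots,L\}$ is a Markov chain with a unique stationary law, and $\cM_L$ is always sampled from this law. Set
\[
p=\frac1{1+\lambda_+},\qquad q=1-p,\qquad j(\rho)=\frac{\lambda_+\rho}{1-\rho}-\frac{\lambda_-(1-\rho)}{\rho},\qquad V=j'(p)=\frac2{pq}.
\]
Then $j(p)=0$, and $j''(p)=0$ exactly when $\lambda_+=\lambda_-$.

\subsection{Main results on the variance of the interface}

\begin{theorem}\label{t:biased}
Suppose $\lambda_+\neq\lambda_-$. There are positive constants $c,C,L_0$ such that, for all $L\ge L_0$,
\[
cL^{2/3}\le\Var\cM_L\le\E\big(\cM_L-(2p-1)L\big)^2\le CL^{2/3}.
\]
\end{theorem}

\begin{theorem}\label{t:unbiased}
Suppose $\lambda_+=\lambda_-$. There are positive constants $C,L_0$ such that, for all $L\ge L_0$,
\[
(\log\log L)^{-C}\le\frac{\Var\cM_L}{L^{1/2}(\log L)^{1/4}}\le(\log\log L)^{C}.
\]
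\end{theorem}

The proof also gives the predicted exponent for the diffusivity, at each large time. Let $Q_t$ be the displacement of a second class particle in the model on $\Z$ with Bernoulli$(p)$ spins (see Section \ref{s:stat}).

\begin{theorem}\label{t:diff}
Suppose $\lambda_+=\lambda_-$. Then $t^{-1}\Var Q_t=(\log t)^{1/2}(\log\log t)^{O(1)}$ as $t\to\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{t:unbiased} falls short of the second statement of \eqref{conj} by the powers of $\log\log L$, which we do not remove. We do not identify a limit law in either regime.
\end{remark}

\subsection{Organization of the paper}
Section \ref{s:prelim} introduces the stationary model and states the estimates we need for it. Section \ref{s:compare} compares it with the anchored model and proves the upper bounds. Sections \ref{s:biased} and \ref{s:unbiased} prove the lower bounds. The estimates of Section \ref{s:est} are proved in Section \ref{s:proofs}, and the exact identities in the appendix.

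\section{Preliminaries}\label{s:prelim}

\subsection{Notation and standard tools}
Positive constants $c,C,\gamma$ depend only on $\lambda_\pm$ and may change from line to line. We write $A\lesssim B$ for $A\le CB$. The shift $\theta_z$ replaces each $\eta_y$ by $\eta_{y+z}$. For a function $X$ of the initial spins and the clocks, let
\[
D_yX=X|_{\eta_y(0)=1}-X|_{\eta_y(0)=0}.
\]

Let $X$ be a square-integrable function of a Poisson process $N$ with intensity $\mu$, and let $D_\omega X$ be its change when a point $\omega$ is added. We use the following facts from \cite{LP,LP2}.
\begin{itemize}
\item \emph{Mecke's formula:} $\Cov(X,N(A))=\int_A\E D_\omega X\,d\mu$. This is also the derivative of $\E X$ with respect to the intensity on $A$.
\item \emph{Poincar\'e's inequality:} $\Var X\le\int\E(D_\omega X)^2d\mu$. Its analogue for independent spins is the Efron--Stein inequality $\Var X\le pq\sum_y\E(D_yX)^2$.
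\item \emph{The Clark--Ocone bound:} if the points $\omega$ have time coordinates $s$, then $\Var X\ge\int\E\big(\E[D_\omega X\mid\cF_{s-}]^2\big)d\mu$, where $\cF_{s-}$ is the past.
\item \emph{The FKG inequality:} increasing functions of $N$ are nonnegatively correlated. The order may be reversed on any fixed part of the space.
\end{itemize}
We also use two facts about independent uniform signs. Bonami's inequality \cite{OD} gives $\|g\|_P\le(P-1)\|g\|_2$ for quadratic polynomials $g$ and $P\ge2$. Next, let $N_I$ be the number of particles in an interval $I$, and let $\nabla_z\Phi$ be the change of $\Phi$ when $\eta_z$ and $\eta_{z+1}$ are exchanged. The spectral gap of symmetric exclusion \cite{Qu} gives
\begin{equation}\label{gap}
\E\Var(\Phi\mid N_I,\eta_{I^c})\lesssim|I|^2\sum_{z,z+1\in I}\E(\nabla_z\Phi)^2 .
\end{equation}

\subsection{The height function and monotonicity}
Define $H$, up to an additive constant, as follows. We require $H(x,t)-H(x-1,t)=\eta_x(t)-p$, and $H(x,\cdot)$ jumps by $\mp1$ when a $\pm$ signal crosses the bond $(x,x+1)$.

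With $K=H(x-1,\cdot)-p$, the dynamics at $x$ reads as follows. A $+$ ring sets $H(x)=K$, a $-$ ring sets $H(x)=K+1$, and when $K$ jumps, $H(x)$ is projected onto $[K,K+1]$. All three maps are monotone and commute with adding a constant. Hence heights are nondecreasing in the boundary and initial heights, nonincreasing in the $+$ clocks and nondecreasing in the $-$ clocks.

Let the clocks run for all real times. Then $H(x,t)$ is determined by $H(x-1,\cdot)$ since the last ring at $x$. So any boundary path $B=H(0,\cdot)$ with locally finitely many unit jumps determines $H(x,t)$ for all $x\ge1$. Put
\[
T=L/V,\qquad F(B)=H(L,T),\qquad f=F(0).
\]
The constant path gives the stationary anchored process. Thus $2f$ has the law of $\cM_L-(2p-1)L$.

\subsection{The stationary model and duality}\label{s:stat}
The three lemmas of this subsection are proved in the appendix.

\begin{lemma}\label{l:burke}
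For each $\rho\in(0,1)$ there is a version of the process on $\Z\times\mathbb R$, invariant under space and time shifts, with the following properties.
\begin{enumerate}
\item[(i)] The spins $\eta(t)$ are i.i.d.\ Bernoulli$(\rho)$ and independent of later clocks. Together with those clocks they determine the later evolution.
\item[(ii)] The $+$ and $-$ signals through a bond are independent Poisson processes of rates $\alpha=\lambda_+\rho/(1-\rho)$ and $1/\alpha$. They are independent of the clocks to the right of the bond.
\item[(iii)] The increments of $(x,t)\mapsto-H(-x,-t)$ have the same law as those of $H$.
\end{enumerate}
\end{lemma}

From now on $H$ denotes this process at density $p$, with $H(0,0)=0$. Here $\alpha=1$, so each $H(x,\cdot)$ has the increments of a symmetric random walk. Let $\cF_s$ be the history up to time $s$.

Compare the evolutions from $\eta_y(0)=0$ and $\eta_y(0)=1$ with the same clocks. The discrepancy stays at its site until a clock rings or a signal arrives there. It then moves right, as an extra $+$ signal or a missing $-$ signal, and settles at a single site. Call its position $Q_t(y)$, and put $Q_t=Q_t(0)$. Then
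\begin{equation}\label{deriv}
D_y\big(H(x,t)-H(z,0)\big)=\one\{Q_t(y)\le x\}-\one\{y\le z\}.
\end{equation}
Let $\bQ_t(y)=Q_t(y')$, where $y'$ is the first empty site of $\eta(0)$ with $y'\ge y$. By monotonicity of heights, $\bQ_t$ is nondecreasing in $y$. Its values are empty sites of $\eta(t)$, so these maps compose over successive time intervals. Define
\[
m_t(y)=\E[\bQ_t(y+1)-\bQ_t(y)\mid\eta(0)].
\]
This is a nonnegative stationary field with mean one.

\begin{lemma}\label{l:sum}
Let $X=H(x,t)-H(0,0)$ with $t\geq 0$. For each $d\ge1$,
\begin{equation}\label{sum}
\sum_{|A|=d}\E\Big[X\prod_{y\in A}(\eta_y(0)-p)\Big]=\frac{(pq)^d}{d!}\,\frac{d^d}{d\rho^d}\big(\rho x-j(\rho)t\big)\Big|_{\rho=p},
\end{equation}
and the sum converges absolutely. Moreover $Q_t$ has all moments, locally uniformly in $t$, and $\E Q_t=Vt$.
\end{lemma}

\begin{lemma}\label{l:var}
Let $a=\lfloor Vt\rfloor$ and $J_t(z)=H(z+a,t)-H(z,0)$. Then
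\begin{align}
\Var\big(H(x,t)-H(0,0)\big)&=pq\,\E|Q_t-x|,\label{var}\\
\Cov\big(J_t(0),J_t(z)\big)&=pq\,\E\big(|Q_t-a|-|z|\big)^+,\label{cov}\\
\int_0^t\|m_s(0)\|_2^2\,ds&\lesssim1+\Var Q_t.\label{energy}
\end{align}
\end{lemma}

\subsection{Estimates for the stationary model}\label{s:est}
For $t\ge20$ and a sufficiently large constant $C_0$, let
\[
\ell(t)=\begin{cases}t^{2/3},&\lambda_+\ne\lambda_-,\\ t^{1/2}(\log t)^{1/4}(\log\log t)^{C_0},&\lambda_+=\lambda_-,\end{cases}
\]
and put $\ell(t)=\ell(20)$ for $t<20$. We write $e_t(M)$ for a bound of the form $C\exp(-(M/\ell(t))^\gamma)$ with $0<\gamma\le1$. The following propositions are proved in Section \ref{s:proofs}.

\begin{proposition}\label{p:tail}
For $t,M\ge0$, $\ \PP(|Q_t-Vt|\ge M)+\PP(|\bQ_t(0)-Vt|\ge M)\le e_t(M)$.
\end{proposition}

\begin{proposition}\label{p:loc}
Let $X=H(x,t)-H(y,0)$, where $|x-Vt-y|\le M/2$. Let $I$ be the interval of radius $M$ about $x-Vt$. Then
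\[
\big\|X-\E[X\mid\eta_I(0),\ \text{clocks after time }0]\big\|_2\le\ell(t)^{1/2}e_t(M).
\]
If we keep only the clocks at points $(z,s)$ with $z-Vs\in I$, the bound becomes $(1+t)^{1/2}e_t(M)$.
\end{proposition}

\begin{proposition}\label{p:bdry}
For $s\ne0$, consider adding $+1$ or $-1$ to $B$ on the half-line that starts at $s$ and does not contain $0$. Let $A_s$ be the event that at least one of these two operations changes $F(B)$. Then $\PP(A_s)\le e_L(|s|)$.
\end{proposition}

\section{Comparison with a diffusive boundary: the upper bounds}\label{s:compare}

Write $\ell=\ell(L)$, $B(x)=H(0,x)$ and $h(x)=H(L,T+x)$, so that $h(0)=F(B)$. Monotonicity gives $f+\inf B\le F(B)\le f+\sup B$. The next lemma localizes these inequalities.

\begin{lemma}\label{l:max}
For $M\ge\ell$,
\[
\Big\|\big(F(B)-f-\max_{|s|\le M}B(s)\big)^+\Big\|_2+\Big\|\big(f+\min_{|s|\le M}B(s)-F(B)\big)^+\Big\|_2\le\ell^{1/2}e_L(M).
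\]
\end{lemma}

\begin{proof}
We treat the first term; the second is symmetric. Let $M_i=2^{i-1}M$ and $a_i=(M_i/\ell)^{\gamma/4}$ for $i\ge0$, with $\gamma$ from Proposition \ref{p:bdry}. In the region $M_i\le|s|<2M_i$, insert independent extra jumps at rate $a_iM_i^{-1/2}$. Each of them lowers the path by one on the side away from $0$. Let $B_i$ be the path with the insertions in regions $0,\dots,i-1$.

Turn on the rate in region $i$ continuously. Every intermediate law has a density with respect to the law of $B$, with second moment at most $\exp(2\sum_{k\le i}a_k^2)\le e^{Ca_i^2}$. Mecke's formula, Cauchy--Schwarz and Proposition \ref{p:bdry} give
\[
\E[F(B_i)-F(B_{i+1})]\lesssim a_iM_i^{1/2}\exp\big(Ca_i^2-\tfrac12a_i^4\big).
\]
The difference lies between $0$ and the number of insertions in region $i$, whose $L^4$ norm is $O(a_iM_i^{1/2})$. Interpolating and summing over $i$, we get $\|F(B)-F(B_\infty)\|_2\le\ell^{1/2}e_L(M)$.

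On either half of region $i\ge1$, the path $B_\infty$ is at most $\max_{|s|\le2M_i}B(s)$ minus a Poisson variable of mean $a_{i-1}M_{i-1}^{1/2}$. This is positive with probability at most $Ce^{-ca_i}$. Hence
\[
\Big\|\big(\sup_{|s|\ge M}B_\infty(s)\big)^+\Big\|_2\lesssim\sum_{i\ge1}M_i^{1/2}e^{-ca_i}\le\ell^{1/2}e_L(M).
\]
The lemma follows from $F(B_\infty)\le f+\sup B_\infty$, $B_\infty\le B$ and $B(0)=0$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{t:biased}--\ref{t:diff}]
By \eqref{var} and Proposition \ref{p:tail}, $\E F(B)^2\lesssim\ell$. Lemma \ref{l:max} with $M=\ell$ and Doob's inequality then give $\E f^2\lesssim\ell$. The upper bound in Theorem \ref{t:diff} follows directly from Proposition \ref{p:tail}.
\end{proof}

For the lower bounds, put $\delta=(\Var f)^{1/2}$. By Lemma \ref{l:burke}(iii), the pair $(-h(-\cdot),-B(-\cdot))$ has the law of $(B,h)$ up to a common additive constant. Replace $f$ by $\E f$ in Lemma \ref{l:max} and apply this duality. We find that, for each $x$, the positive part of each of
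\begin{equation}\label{three}
h(x)-\E f-\max_{|y-x|\le M}B(y),\qquad B(x)+\E f-\max_{|y-x|\le M}h(y),\qquad\min_{|y-x|\le M}h(y)-B(x)-\E f
\end{equation}
has $L^2$ norm at most $\delta+\ell^{1/2}e_L(M)$.

\section{The biased case: lower bound in Theorem \ref{t:biased}}\label{s:biased}

Here $\ell=L^{2/3}$. Recall that $B(0)=0$.

\begin{lemma}\label{l:nondeg}
There is $c>0$ such that, for large $L$, $|x|\le T/2$ and either sign,
\[
\PP\big(\pm h(x)\ge c(\ell+|x|)^{1/2}\big)\ge c .
\]
\end{lemma}

\begin{proof}
The variable $h(x)$ is centred, and $\E h(x)^2\lesssim\ell+|x|$ by \eqref{var}. By the Paley--Zygmund inequality for $h(x)^\pm$, it suffices to prove $\E|h(x)|\gtrsim(\ell+|x|)^{1/2}$. If $|x|\ge K_0\ell$ for a large constant $K_0$, this holds because $h(x)-h(0)$ is a random walk.

Let $|x|\le K_0\ell$, and put $\kappa_{yz}=\E[h(x)(\eta_y(0)-p)(\eta_z(0)-p)]$. Since $j''(p)\ne0$, \eqref{sum} gives $|\sum_{y<z}\kappa_{yz}|\gtrsim L=\ell^{3/2}$. For $M/\ell$ large, Proposition \ref{p:loc} and Bessel's inequality show that the pairs contained in $[-2M,2M]$ but not in $[-M,M]$ contribute at most $M\ell^{1/2}e_L(M)$. Summing dyadically, we can choose a constant $K_1$ so that
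\[
S=\sum_{-K_1\ell\le y<z\le K_1\ell}(\eta_y(0)-p)(\eta_z(0)-p)
\]
satisfies $|\E[h(x)S]|\gtrsim\ell^{3/2}$. Since $\|S\|_4\lesssim\ell$, we get $\|h(x)\|_{4/3}\gtrsim\ell^{1/2}$. Interpolation with the $L^2$ bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:biased}, lower bound]
Fix $K\ge2$, put $M=K\ell$, and take $L$ large. Cover $[-M,M]$ by $O(\log K)$ intervals, where the interval centred at $x$ has length $c'(\ell+|x|)$. If $c'$ is small enough, Lemma \ref{l:nondeg} and Doob's inequality show that, for each interval, the event that $h\le-c\ell^{1/2}/2$ throughout it has probability at least $c/2$.

These events are decreasing in the $-$ clocks, in the upward jumps of $B$ at positive times, and in its downward jumps at negative times. They are increasing in the remaining Poisson points. The FKG inequality therefore gives
\[
\PP\Big(\max_{|y|\le M}h(y)\le-c\ell^{1/2}/2\Big)\ge K^{-C},
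\]
with $C$ independent of $K$. The same bound holds for $\min_{|y|\le M}h(y)\ge c\ell^{1/2}/2$.

Use the second quantity in \eqref{three} if $\E f\ge0$, and the third otherwise. We obtain
\[
\delta+C\ell^{1/2}e^{-K^\gamma}\ge c\,\ell^{1/2}K^{-C}.
\]
Taking $K$ to be a large constant gives $\delta^2\gtrsim\ell$.
\end{proof}

\section{The unbiased case: lower bounds in Theorems \ref{t:unbiased} and \ref{t:diff}}\label{s:unbiased}

Now $p=1/2$, $V=8$ and $\E f=0$. Let $L$ be large and put $n=\log L$. We write $A\lessapprox B$ for $A\le(\log n)^CB$. For $1\le t\le L$ set
\[
r(t)=\big\lceil(\log n)^{C_1}t^{1/2}n^{1/4}\big\rceil .
\]
We take $C_1$ so large that the bounds $e_t$ of Sections \ref{s:est} and \ref{s:compare} satisfy
\begin{equation}\label{poly}
e_t(M)\le n^{-50}(r(t)/M)^{50}\qquad\text{for }M\ge r(t)/100 .
\end{equation}

Write $\sigma_A=\prod_{y\in A}\sigma_y$, and let $\E_M$ denote conditional expectation given the spins in $[-M,M]$. For a centred function $g=\sum_A\hat g(A)\sigma_A$, define
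\[
\hat g^\circ(A)=\sum_z\hat g(A+z),\qquad g^\circ=\sum_{\min A=0}\hat g^\circ(A)\sigma_A,\qquad\langle g,g'\rangle=\sum_z\E[g\,\theta_zg']=\E[g^\circ g'^\circ],
\]
and put $\|g\|_*=\|g^\circ\|_2$. If $g=\E_Mg$, then $\|g\|_*\lesssim M^{1/2}\|g\|_2$, and $g^\circ$ involves only sets of diameter at most $2M$. For the functions below, all these sums converge by decomposition into the dyadic pieces $\E_{2M}g-\E_Mg$.

For integer $t$, define functions $G_t$ and $G_t^*$ of a configuration by
\[
G_t(\eta(0))=\E[J_t(0)\mid\eta(0)],\qquad\theta_{Vt}G_t^*(\eta(t))=\E[J_t(0)\mid\eta(t)].
\]
By duality, $G_t^*$ is the image of $G_t$ under the reflection $y\mapsto1-y$. With $r=r(t)$, we have $\|G_t\|_2^2\lesssim r$. Proposition \ref{p:loc} gives, for $M\ge r/4$,
\begin{equation}\label{Gloc}
\|G_t-\E_MG_t\|_2\lesssim n^{-50}r^{1/2}\Big(\frac rM\Big)^{50},\qquad
\Big(\sum_{\substack{\min A=0\\ \diam A\ge M}}\hat G_t^\circ(A)^2\Big)^{1/2}\lesssim n^{-50}r\Big(\frac rM\Big)^{49}.
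\end{equation}
In terms of $\mu=2\rho-1$ we have $j=4\mu/(1-\mu^2)$, so \eqref{sum} gives
\begin{equation}\label{cubic}
\sum_{|A|=1}\hat G_t(A)=0,\qquad\sum_{|A|=3}\hat G_t(A)=-4t .
\end{equation}

The proof has three parts. We first find a range of times at which $G_t$ is small. We then show that the diffusivity is large at one of these times. Finally we add up martingale increments of that duration to obtain fluctuations at scale $L$.

\subsection{A range of nearly linear scales}

\begin{proposition}\label{p:good}
There is an integer $\tau$ with $L^{1/100}\le\tau\le n\tau\le L^{1/20}$ such that, for all integers $t\in[\tau,n\tau]$,
\[
\|G_t\|_*\lessapprox r(t)n^{-1/2}\lessapprox t/r(t).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the scale.} Put
\[
U_s(y)=\E[\bQ_s(y)\mid\eta(0)]-Vs,\qquad W(y)=\frac1L\int_0^LU_s(y)\,ds,\qquad m(y)=W(y+1)-W(y).
\]
The field $m$ is stationary and nonnegative, with mean one. By \eqref{energy}, $\E m(0)^2\le n$.

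Let $X_k$ be the average of $m$ over $[0,2^k)$. By Jensen's inequality, $\E[X_k\log X_k]$ is nonincreasing in $k$ and lies in $[0,\log n]$. Fix a large constant $C_2$ and write $k'=k+\lceil C_2\log n\rceil$. By the pigeonhole principle there is $k$ with $L^{1/100}\le2^k\le L^{1/50}$ and
\[
\vartheta:=\E[X_k\log X_k]-\E[X_{k'}\log X_{k'}]\lesssim(\log n)^2/n .
\]
Take $\tau=\lceil4^kn^{100}\rceil$. Fix $t\in[\tau,n\tau]$ and put $r=r(t)$, so that $2^kn^{50}\le r\le2^kn^{52}$.

\emph{Step 2: a covariance bound.} Let $b$ be a field, jointly stationary with $m$, such that
\begin{enumerate}
\item[(a)] $|b|\le1$ and $\E|b(1)-b(0)|\le2/r$;
\item[(b)] the averages of $b$ and $b^2$ over $[0,2^{k'})$ are within $n^{-10}$ of their means in $L^2$.
\end{enumerate}
We claim that
\begin{equation}\label{hell}
|\Cov(m(0),b(0))|\lesssim\vartheta+\big(\vartheta\,\E b(0)^2\big)^{1/2}+n^{-4}.
\end{equation}
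Choose $z$ uniformly in $[0,2^{k'})$. Let $X$ be the average of $m$ over the dyadic block of length $2^k$ containing $z$, and let $Y=X_{k'}$. Then
\[
\E(\sqrt X-\sqrt Y)^2\le\E[X\log(X/Y)-X+Y]=\vartheta .
\]
By (a) and Cauchy--Schwarz, $|\E[(m(z)-X)b(z)]|\lesssim(n2^k/r)^{1/2}$. By (b), $\E[Yb(z)^i]=\E b(0)^i+O(n^{-9})$ for $i=1,2$. So the covariance equals $\E[(X-Y)b(z)]+O(n^{-9})$. Now \eqref{hell} follows from Cauchy--Schwarz and
\[
|X-Y|\le(\sqrt X-\sqrt Y)^2+2\sqrt Y\,|\sqrt X-\sqrt Y|.
\]

\emph{Step 3: transport by the flow.} Let $W'$ and $m'$ denote $W$ and $m$ evaluated at the configuration $\eta(t)$. The composition property of $\bQ$ gives
\begin{equation}\label{harm}
\E[W'(\bQ_t(y))\mid\eta(0)]-Vt-W(y)=\frac1L\Big(\int_L^{L+t}-\int_0^t\Big)(U_s(y)-y)\,ds.
\end{equation}
The right side has $L^2$ norm at most $Ct\ell(2L)/L\le1$.

Let $\zeta(y)=U_t(y+r)-U_t(y)-r$, and let $\bar\zeta(y)$ be its projection onto $[-r,r]$. By \eqref{poly}, $\|\zeta(0)-\bar\zeta(0)\|_2\lesssim rn^{-20}$. Put $\varepsilon=\|\bar\zeta(0)\|_2/r$ and
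\[
a(z)=\sum_y\bar\zeta(y)\one\{y\le z<y+r\},\qquad a'(z)=\sum_y\bar\zeta(y)\one\{\bQ_t(y)\le z<\bQ_t(y+r)\}.
\]
Translation invariance gives
\begin{align*}
\E[m(0)a(0)]&=\E\big[\bar\zeta(0)\big(W(r)-W(0)\big)\big],\\
\E[m'(0)a'(0)]&=\E\big[\bar\zeta(0)\big(W'(\bQ_t(r))-W'(\bQ_t(0))\big)\big].
\end{align*}
By \eqref{harm}, these differ by $O(r)$. In the same way, $\E a'(0)-\E a(0)=\E[\bar\zeta(0)\zeta(0)]\ge\varepsilon^2r^2$. Therefore
\begin{equation}\label{eps}
\varepsilon^2r^2\le\Cov(m(0),a(0))-\Cov(m'(0),a'(0))+Cr .
\end{equation}

We check (a) and (b) for $a/r^2$ and $a'/r^2$. We have $|a|\le r^2$ and $|a(z+1)-a(z)|\le2r$. Also $a'=a\circ Z$, where $Z(z)=\max\{y:\bQ_t(y)\le z\}$ has nonnegative increments of mean one. This proves (a).

For (b), choose $C_3$ so that $M=rn^{C_3}$ satisfies $e_t(M/4)\le L^{-100}$. By \eqref{deriv} and Propositions \ref{p:tail} and \ref{p:loc}, $\bQ_t(y)$ agrees, outside an event of probability $L^{-50}$, with a function of the initial spins and clocks in the strip $\{(x,s):|x-y-Vs|\le3M\}$. Consequently each value of $a/r^2$ or $a'/r^2$ is within $L^{-1}$, in $L^1$, of a function of the variables in a strip of width $O(M)$. Disjoint strips are independent, so (b) holds once $C_2$ is large enough.

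Finally, Cauchy--Schwarz gives $\E a(0)^2\le\varepsilon^2r^4$ and
\[
\E a'(0)^2\le r\,\E[\bar\zeta(0)^2(\zeta(0)+r)]\lesssim(\varepsilon^2+n^{-20})r^4 .
\]
Since $m'$ has the law of $m$, \eqref{hell} applies to both terms of \eqref{eps}. Thus $\varepsilon^2\lesssim\vartheta+\vartheta^{1/2}\varepsilon+n^{-4}$, and hence $\|\zeta(0)\|_2\lessapprox rn^{-1/2}$.

\emph{Step 4: from $\zeta$ to $G_t$.} Summing \eqref{deriv} gives
\[
\E[Q_t(y)\mid\eta(0)]-Vt-y=-\sum_zD_y\theta_zG_t.
\]
Evaluate $\zeta(0)$ at $\eta_0=\eta_r=0$; this at most doubles its norm. For $A\subset[1,r/2]$, the coefficient of $\sigma_A$ in the resulting function is
\[
2\hat G_t^\circ(A\cup\{0\})-2\hat G_t^\circ(A\cup\{r\}).
\]
For nonempty $A$, the sets $A\cup\{r\}$ have diameter at least $r/2$, and no two of them are translates. Together with \eqref{Gloc} and \eqref{cubic}, this yields $\|G_t\|_*\lesssim\|\zeta(0)\|_2+rn^{-50}$.
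\end{proof}

\subsection{A time of large diffusivity}

\begin{proposition}\label{p:large}
There is an integer $t\in[\tau,n\tau]$ with $\Var Q_t\gtrapprox r(t)^2$.
\end{proposition}

\begin{proof}
Let $\phi(x)=(1-|x|)^+$. For a width $w\ge r(\tau)$, put $S=w^{-1/2}\sum_y\phi(y/w)\sigma_y$ and $g=S^3$. Then $\|g\|_*\lesssim w^{1/2}$, and for $|A|=3$,
\[
\hat g^\circ(A)=3w^{-1/2}+O(w^{-3/2}\diam A).
\]
By Cauchy--Schwarz, \eqref{Gloc} and Proposition \ref{p:good},
\[
\sum_{\min A=0,\ |A|=3}|\hat G_\tau^\circ(A)|\diam A\lessapprox\tau\,r(\tau),
\]
and the same holds for $G_\tau^*$. By \eqref{cubic}, we can therefore fix $w=(\log n)^Cr(\tau)$ so that $|\langle g,G_\tau^*\rangle|\ge\tau w^{-1/2}$.

Let $g_i=\E[\theta_{Vi\tau}g(\eta(i\tau))\mid\eta(0)]$. For $K\le n$, split $J_{K\tau}$ into $K$ successive increments. The Markov property gives
\[
\langle g,G_{K\tau}^*\rangle=\sum_{i=0}^{K-1}\langle g_i,G_\tau^*\rangle .
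\]
Proposition \ref{p:good}, at the times $K\tau$ and $\tau$, now implies
\[
K\tau w^{-1/2}\lessapprox K^{1/2}\tau w^{-1/2}+K\tau w^{-1}\max_{i<K}\|g_i-g\|_* .
\]
Take $K$ to be a sufficiently large power of $\log n$. Then $\|g_i-g\|_*\gtrapprox w^{1/2}$ for some $1\le i<K$. Put $t=i\tau$, so that $r(t)\lessapprox w$.

An extra particle changes $g$ by at most $Cw^{-1/2}(1+S^2)$, and only if it lies in $[-w,w]$. So for $|y|\ge2w$,
\[
\|D_yg_i\|_2^2\lesssim w^{-1}\PP(|Q_t-Vt|\ge|y|/2)^{1/2}.
\]
The Efron--Stein inequality, \eqref{poly} and a dyadic decomposition give
\[
\|g_i-g\|_*\lessapprox w^{1/2}\big(\|g_i-g\|_2+n^{-5}\big).
\]
Thus $\|g_i-g\|_2\gtrapprox1$.

On the other hand, $\E[\sigma_x(t)\sigma_0(0)]=\PP(Q_t=x)$. Hence $\Delta=\theta_{Vt}S(\eta(t))-S(\eta(0))$ satisfies
\[
\E\Delta^2=\frac1w\,\E\sum_y\Big(\phi\Big(\frac{y+Q_t-Vt}w\Big)-\phi\Big(\frac yw\Big)\Big)^2\lesssim\frac{\Var Q_t}{w^2}.
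\]
Since $\|S\|_8\lesssim1$, H\"older's inequality gives $\|g_i-g\|_2\lesssim\|\Delta\|_4\lesssim\|\Delta\|_2^{1/3}$. We conclude that $\Var Q_t\gtrapprox w^2\gtrapprox r(t)^2$.
\end{proof}

\subsection{Test martingales}

Fix $t$ from Proposition \ref{p:large}, and put $r=r(t)$ and $\nu=\frac14\Var Q_t$. By \eqref{cov}, the covariances $\Cov(J_t(0),J_t(z))$ are nonnegative and sum to $\nu$.

Let $u\in[2,n^{1/200}]$ be an integer, to be chosen at the end. Implied constants below do not depend on $u$. Put
\[
M=r(L),\qquad R=u^4M,\qquad d=u^{-16}M,\qquad\cG=d\Z\cap[0,R].
\]
We consider $O(u^{20})$ \emph{observables} $\psi$, each with an associated interval $I$. They are $\max_\cG h$, with $I=[0,R]$, and $h(x)$ for $x\in\cG$, with $I=\{x\}$. Each has variance $O(R)$.

For $2R\le s\le T$, the variable $\Psi_s=\E[\psi\mid\cF_s]$ is a function of $H(\cdot,s)$ that commutes with adding constants. Let $\cD(\Psi)=\sum_z\E(\nabla_z\Psi)^2$, where the exchange at $(z,z+1)$ alters only the height at $z$. Such an exchange is the effect of a clock at $z$, so the Clark--Ocone bound gives $\int_{2R}^T\cD(\Psi_s)\,ds\lesssim R$.

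Let $K=\lfloor(T-2R)/t\rfloor-1$. By averaging, we can choose $s_0\in[2R,2R+t]$ so that the times $s_i=s_0+it$ satisfy, for all observables at once,
\begin{equation}\label{dir}
\frac1K\sum_{i=0}^K\cD(\Psi_{s_i})\lesssim u^{20}R/L .
\end{equation}
Proposition \ref{p:large} and the definition of $r$ give
\begin{equation}\label{size}
M^2\lessapprox K\nu\lesssim Kr^2\lessapprox M^2 .
\end{equation}

We use three cutoff functions. The function $\chi^0$ equals $1$ on $[-M,R+M]$ and $0$ outside $[-2M,R+2M]$. The function $\chi^1$ equals $1$ on $[4M,R-4M]$ and $0$ outside $[3M,R-3M]$. Both are linear in between, and $\chi^2=\chi^0-\chi^1$.

Work in the moving frame $H_i(z)=H(\lfloor Vs_0\rfloor+Vit+z,s_i)$. In this frame the characteristic line through $(L,T+x)$ sits at $z=-Vx+O(1)$. For a cutoff $\chi$, write $\chi_z=\chi(-z/V)$ and define
\[
\mathcal V_i=\sum_z\chi_z\big(H_{i+1}(z)-H_i(z)\big),\qquad Y_\chi=\sum_{i=0}^{K-1}\big(\mathcal V_i-\E[\mathcal V_i\mid\cF_{s_i}]\big).
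\]
Orthogonality of martingale increments gives $\E Y_\chi^2\le K\nu\sum_z\chi_z^2$. Therefore
\begin{equation}\label{Ynorm}
\|Y_{\chi^0}\|_2+\|Y_{\chi^1}\|_2\lessapprox u^2M^{3/2},\qquad\|Y_{\chi^2}\|_2\lessapprox M^{3/2}.
\end{equation}

\begin{proposition}\label{p:test}
Suppose that a cutoff $\chi$ equals a constant $\kappa$ on the $M$-neighbourhood of the interval $I$ of an observable $\psi$. Then
\[
\big|\E[\psi Y_\chi]-\kappa K\nu\big|\lessapprox u^{14}n^{-1/4}M^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to $g=G_t^*-G_t$.} Let $I'$ be the set of sites within distance $M$ of $-VI$, and let $\bar H_i$ be the average of $H_i$ over $I'$. Then $\Phi_i=\Psi_{s_i}-\bar H_i$ is a function of the spins at time $s_i$, which we read in the moving frame. It satisfies
\[
\|\Phi_i\|_2^2\lesssim R,\qquad\cD(\Phi_i)\lesssim\cD(\Psi_{s_i})+1/M.
\]
Let $\Phi_i'$ be its conditional expectation given the spins in $I'$. A spin can change $\psi-\bar H_i$ only if it changes $h(x)-\bar H_i$ for some $x\in\cG\cap I$. So the Efron--Stein inequality, \eqref{deriv} and \eqref{poly} give
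\begin{equation}\label{Philoc}
\|\Phi_i-\Phi_i'\|_2\lesssim n^{-10}M^{1/2}.
\end{equation}

For any function $g$ of the spins, write $g_\chi=\sum_z\chi_z\theta_zg$. The martingale and Markov properties give
\begin{align*}
\E[\psi Y_\chi]&=\sum_{i<K}\E[(\Psi_{s_{i+1}}-\Psi_{s_i})\mathcal V_i]\\
&=\sum_{i<K}\Big(\E[(\bar H_{i+1}-\bar H_i)\mathcal V_i]+\E[\Phi_{i+1}(G_t^*)_\chi]-\E[\Phi_i(G_t)_\chi]\Big).
\end{align*}
We have $\chi_z=\kappa$ within distance $M$ of $I'$, and $r\le M^{1/10}$. By \eqref{cov} and \eqref{poly}, the first term in the bracket is $\kappa\nu+O(1)$. After regrouping the other terms, the two left over at the ends are $O(Rr)$. With $g=G_t^*-G_t$ we obtain
\begin{equation}\label{reduce}
\E[\psi Y_\chi]=\kappa K\nu+\sum_{i=1}^{K-1}\E[\Phi_ig_\chi]+O(K+Rr).
\end{equation}

\emph{Step 2: removing a gradient.} Put $\tilde g=r^{-1}\sum_{y=1}^r\theta_yg^\circ$. The summands are orthogonal, and $\tilde g^\circ=g^\circ$. By Proposition \ref{p:good} and \eqref{Gloc}, there is $\beta\lessapprox(r/n)^{1/2}$ with
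\begin{equation}\label{gt}
\|\tilde g\|_2\le\beta,\qquad\|\tilde g-\E_{2^kr}\tilde g\|_2\le\beta2^{-40k}\quad(k\ge0).
\end{equation}

Suppose that $e$ depends only on the spins in $[-w,w]$ and that $e^\circ=0$. The coefficient of $\sigma_A$ in $e_\chi$ is then $\sum_z(\chi_z-\chi_{\min A})\hat e(A-z)$, a sum with $O(w)$ nonzero terms. By Cauchy--Schwarz,
\[
\|e_\chi\|_2^2\lesssim w^3\|e\|_2^2\sum_z(\chi_{z+1}-\chi_z)^2\lesssim w^3\|e\|_2^2/M .
\]
Apply this to $e=g'-\tilde g'$, where $g'$ runs over $\E_rg$ and the subsequent dyadic pieces of $g$. Using \eqref{Gloc}, we get $\|(g-\tilde g)_\chi\|_2\lesssim r^2M^{-1/2}$.

Since $(g-\tilde g)^\circ=0$, we also have
\[
\E[\Phi_i'(g-\tilde g)_\chi]=\sum_z(\chi_z-\kappa)\,\E[\Phi_i'\,\theta_z(g-\tilde g)].
\]
Only sites at distance at least $M$ from $I'$ contribute, so this is $O(1)$ by \eqref{Gloc} and \eqref{gt}. Combining these bounds with \eqref{Philoc},
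\begin{equation}\label{grad}
|\E[\Phi_i(g-\tilde g)_\chi]|\lesssim n^{-10}r^2 .
\end{equation}

\emph{Step 3: the spectral gap.} Let $I_k=[-2^kr,2^kr]$. For any centred function $e$,
\[
\big\|\E[e\mid N_{I_k}]\big\|_2^2=\sum_{l\ge1}\binom{|I_k|}{l}^{-1}\Big(\sum_{A\subset I_k,\,|A|=l}\hat e(A)\Big)^2 .
\]
We claim that $\|\E[\tilde g\mid N_{I_k}]\|_2\lesssim\beta4^{-k}$.

If $e$ depends only on $I_{k'}$ with $k'\le k$, and has only degrees $l\ge4$, then Cauchy--Schwarz bounds the norm above by $(|I_{k'}|/|I_k|)^2\|e\|_2$. Summing over the dyadic pieces in \eqref{gt} proves the claim for degrees $l\ge4$.

For $l\le3$, the degree $l$ coefficients of $\tilde g$ sum to zero, because $G_t^*$ is a reflection of $G_t$. Their sum over $A\subset I_k$ is therefore minus their sum over $A\not\subset I_k$. By \eqref{gt}, this is $O(\beta2^{-40k}|I_k|^{l/2})$. The claim follows.

Put $\gamma_k=\E_{2^kr}\tilde g-\E[\tilde g\mid N_{I_k}]$, $\gamma_{-1}=0$ and $g_k=\gamma_k-\gamma_{k-1}$. Then $\tilde g=\sum_kg_k$. Each $g_k$ depends only on $I_k$, and satisfies $\E[g_k\mid N_{I_k}]=0$ and $\|g_k\|_2\lesssim\beta4^{-k}$. By \eqref{gap},
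\[
|\E[\Phi_i\,\theta_zg_k]|\lesssim2^kr\,\|g_k\|_2\Big(\sum_{y\in z+I_k}\E(\nabla_y\Phi_i)^2\Big)^{1/2}.
\]
Sum over the $O(R)$ sites $z$ with $\chi_z\ne0$ using Cauchy--Schwarz, and then over $k$:
\[
|\E[\Phi_i\tilde g_\chi]|\lesssim\sum_k(2^kr)^{3/2}\beta4^{-k}\big(R\,\cD(\Phi_i)\big)^{1/2}\lessapprox r^2n^{-1/2}\big(R\,\cD(\Phi_i)\big)^{1/2}.
\]
By \eqref{dir}, the average over $i$ of $R\,\cD(\Phi_i)$ is $\lessapprox u^{28}n^{1/2}$. The proposition now follows from \eqref{size}, \eqref{reduce} and \eqref{grad}.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{t:unbiased}, lower bound]
Let $\mathcal E_1$ be the largest positive part of the first two quantities in \eqref{three} over $x\in\cG$. Let $\mathcal E_2$ be the largest oscillation of $B$ or $h$ between consecutive points of $\cG$. Fourth moments give $\|\mathcal E_2\|_2\lesssim(Rd)^{1/4}$. Thus $\mathcal E=\mathcal E_1+2\mathcal E_2$ satisfies
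\begin{equation}\label{err}
\|\mathcal E\|_2\lesssim u^{20}\delta+u^{-3}M^{1/2}.
\end{equation}
Let $\cG'=\cG\cap([0,2M]\cup[R-2M,R])$, and define
\[
\psi=\max_\cG h,\qquad\psi'=\max\Big\{\max_{\cG'}h,\ \max_{[M,R-M]}B\Big\},\qquad\Xi=\psi-\max_{[0,R]}B .
\]
The first quantity in \eqref{three} gives $\psi\le\psi'+\mathcal E$, and the second gives $\psi'\le\psi+\mathcal E$. In the same way,
\[
|\Xi|\le\mathcal E+\Big(\max_{[-M,R+M]}B-\max_{[0,R]}B\Big)+\Big(\max_{[-M,R+M]}h-\max_{[0,R]}h\Big).
\]
The reflection principle gives $\PP(\max_{[0,R]}B\le a)\lesssim(a+1)R^{-1/2}$. This maximum is independent of $\max_{[-M,0]}B$. The right endpoint and the walk $h$ are treated in the same way. So each bracket has second moment $O(M^{3/2}R^{-1/2})$, and
\begin{equation}\label{Xi}
\|\Xi\|_2\lesssim\|\mathcal E\|_2+M^{1/2}/u .
\end{equation}

Since $\max_{[0,R]}B$ is $\cF_{s_0}$-measurable,
\begin{equation}\label{split}
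\E[\psi Y_{\chi^0}]=\E[\Xi\,Y_{\chi^2}]+\E[(\psi-\psi')Y_{\chi^1}]+\E[\psi'Y_{\chi^1}].
\end{equation}
The variable $\sum_{x\in\cG'}h(x)-\psi'$ is nondecreasing in each $h(x)$. Given $\cF_{s_i}$, both this variable and $\mathcal V_i$ are nondecreasing in the later $-$ clocks and nonincreasing in the later $+$ clocks. The FKG inequality and Proposition \ref{p:test} with $\kappa=0$ therefore give
\[
\E[\psi'Y_{\chi^1}]\le\sum_{x\in\cG'}\E[h(x)Y_{\chi^1}]\lessapprox u^{34}n^{-1/4}M^2 .
\]
On the left of \eqref{split}, apply Proposition \ref{p:test} with $\kappa=1$ and \eqref{size}. Bound the first two terms on the right by \eqref{Ynorm}, \eqref{err} and \eqref{Xi}. After dividing by $M^2$, we obtain
\[
1\lessapprox u^{-1}+u^{22}\delta M^{-1/2}+u^{34}n^{-1/4}.
\]
Take $u$ to be a sufficiently large power of $\log n$. The first and last terms can then be absorbed. Hence $\delta^2\gtrapprox M\ge L^{1/2}(\log L)^{1/4}$.
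\end{proof}

\begin{proof}[Proof of Theorem \ref{t:diff}, lower bound]
Take $u=2$. Proposition \ref{p:test} gives $\E[h(0)Y_{\chi^0}]\gtrapprox M^2$, so $\Var h(0)\gtrapprox M$ by \eqref{Ynorm}. By \eqref{var}, $\E|Q_T-VT|\gtrapprox M$ at every large time $T=L/8$. For $T\le s\le T+1/8$ we have $\E|Q_s-Q_T|\le1$, because the particle moves only to the right. The bound therefore extends to all large times, and Jensen's inequality finishes the proof.
\end{proof}

\section{Proofs for the estimates in Section \ref{s:est}}\label{s:proofs}

\subsection{Proof of Proposition \ref{p:tail}}

\emph{Step 1: a differential identity.} Let $F_x=H(x,t)-H(0,0)$. By Lemma \ref{l:burke}(iii), the net rate at which signals cross the bond $(0,1)$ in the reversed process is
\[
w=\sum_{k\ge1}\Big(\lambda_+\prod_{i=1}^k\eta_i-\lambda_-\prod_{i=1}^k(1-\eta_i)\Big).
\]
Hence $\E[H(0,\epsilon)-H(0,0)\mid\eta(\epsilon)]=-\epsilon\,w(\eta(\epsilon))+o(\epsilon)$ in $L^2$. Splitting $H(x,t+\epsilon)-H(0,0)$ at the point $(0,\epsilon)$ gives
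\[
\partial_t\Var F_x=2-2\E[w(\eta(0))F_x].
\]
By \eqref{var} and $\E Q_t=Vt$, this is equivalent to
\begin{equation}\label{ode0}
pq\,\partial_t\E(x-Q_t)^+=-\E[wF_x].
\end{equation}

Put $s_i=\eta_i(0)-p$. Let $g_k(s_1,\dots,s_k)$ be the $k$th summand of $w$, viewed as a multilinear polynomial, with its constant and linear parts removed. Then $w=\sum_ia_is_i+\sum_kg_k$, where the $a_i$ decay exponentially and $\sum_ia_i=V$. The lowest degree present in $g_k$ is at least $d$, where $d=2$ in general and $d=3$ in the unbiased case.

Let $P$ be a sufficiently large even integer. Put
\[
\phi(z)=(z-Vt)^P,\qquad\phi_1(z)=\phi(z)-\phi(z-1),\qquad\phi_2(z)=\phi_1(z+1)-\phi_1(z)\ge0,
\]
and define $M=M(t)$ by $M^P=\E\phi(Q_t)+P^{3P}$. Up to an affine function, $\phi(z)$ equals $\sum_{x<0}\phi_2(x)(x-z)^++\sum_{x\ge0}\phi_2(x)(z-x)^+$. Thus \eqref{ode0} and \eqref{deriv} give
\begin{equation}\label{ode}
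\frac d{dt}M^P=\Big(\sum_ia_i\E\phi_1(Q_t+i)-VP\,\E(Q_t-Vt)^{P-1}\Big)-\frac1{pq}\sum_k\mathcal R(g_k),
\end{equation}
where $\mathcal R(g)=\sum_x\phi_2(x)\E[gF_x]$. The sums converge locally uniformly in $t$ by \eqref{speed} in the appendix. By Taylor's formula, the bracket is at most $CP^2M^{P-2}$.

\emph{Step 2: doubling the blocks.} Fix $k$. Let $S_i^N$ be the average of $s$ over $((i-1)N,iN]$, and put $g_k^N=g_k(S_1^N,\dots,S_k^N)$. Let $N_k$ be the largest power of two not exceeding $\max\{1,M/(Pk)\}$. We write
\[
g_k=g_k^{N_k}+\sum_{N=1,2,4,\dots,\ N<N_k}(g_k^N-g_k^{2N}).
\]
In this proof $\Gamma_k$ denotes a bound of the form $(kP)^Ce^{-ck/P}$, so that $\sum_k\Gamma_k\le P^C$. All the sites involved lie in $[1,kN_k]$. Since $M\ge P^3$, we have $(M+kN_k+2)^{P-a}\lesssim e^{k/P^2}M^{P-a}$ for $0\le a\le3$. The factor $e^{k/P^2}$ can be absorbed in $\Gamma_k$.

Let $A$ be a first partial derivative of $g_k$, evaluated at averages of $s$ over disjoint blocks of length at least $N$. Some arguments may instead be zero. Then
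\begin{equation}\label{Abound}
\|A\|_P\le\Gamma_kN^{-(d-1)/2}.
\end{equation}
To see this, apply Taylor's formula with integral remainder to the two products in $g_k$. The remainder of order $l$ has at most $k^l$ terms. Each term is a product of independent factors, of which $l$ are block averages with $L^P$ norm $O(\sqrt{P/N})$. The other factors lie in $[0,1]$ and have mean $p$ or $q$, so their norms are at most $\max(p,q)^{1/P}$. This proves \eqref{Abound}. In the unbiased case $g_k$ is odd. The same argument then shows that the quadratic part $A^{(2)}$ of $A$ satisfies
\begin{equation}\label{A4}
\|A^{(2)}\|_P\le\Gamma_kN^{-1},\qquad\|A-A^{(2)}\|_P\le\Gamma_kN^{-2}.
\end{equation}

At the largest scale, write $g_k^{N_k}=\sum_iS_i^{N_k}A_i$, where $A_i=\partial_ig_k(S_1^{N_k},\dots,S_{i-1}^{N_k},0,\dots,0)$ is centred. For $y$ in the $i$th block, \eqref{deriv} gives $\mathcal R(s_yA_i)=-pq\,\E[A_i\phi_1(Q_t(y))]$. H\"older's inequality, \eqref{Abound} and $N_k\ge M/(2Pk)$ yield
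\begin{equation}\label{top}
|\mathcal R(g_k^{N_k})|\le\Gamma_kM^{P-1-(d-1)/2}.
\end{equation}

To pass from $g_k^N$ to $g_k^{2N}$, replace $S_i^N$ by $S_i^{2N}$ in the order $i=k,k-1,\dots,1$. At step $i$ the difference is $A(S_i^N-S_i^{2N})$. Here $A$ is as in \eqref{Abound} and does not depend on the sites in $((i-1)N,2iN]$. Summation by parts gives
\[
S_i^N-S_i^{2N}=\sum_{(i-1)N<z<2iN}\kappa(z)(\eta_z-\eta_{z+1}),\qquad0\le\kappa\le1 .
\]

\emph{Step 3: positivity.} Define a measure $\mu_z$ on pairs consisting of a realization and a site $x$ by
\[
\mu_z[Y]=q^{-2}\sum_x\E\big[Y(x)\one\{\eta_z(0)=\eta_{z+1}(0)=0,\ \bQ_t(z)\le x<\bQ_t(z+1)\}\big].
\]
Suppose $A$ does not depend on $\eta_z,\eta_{z+1}$. Then \eqref{deriv} and the monotonicity of $\bQ_t$ give
\[
\E[A(\eta_z-\eta_{z+1})F_{x'}]=pq\,\mu_z[A\one\{x=x'\}].
\]
Taking $A=1$ and using \eqref{deriv} again shows that $\mu_z$ is a probability measure, under which $x$ has the law of $z+Q_t$. We conclude that $\mathcal R(g_k^N-g_k^{2N})$ is $pq$ times the sum, over $i$ and $z$, of $\kappa(z)\mu_z[A\phi_2(x)]$.

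Telescoping in $z$ and applying Cauchy--Schwarz,
\[
\sum_z\mu_z[|A|^{P/2}]\le q^{-2}\E\big[|A|^{P/2}(\bQ_t(2kN)-\bQ_t(0))\big]\lesssim(M+k)\|A\|_P^{P/2}.
\]
Here we used the bound
\begin{equation}\label{barQ}
\|\bQ_t(0)-Vt\|_l\lesssim\|Q_t-Vt\|_{2l}+l,
\end{equation}
which follows by summing over the position of the first empty site and using Cauchy--Schwarz. H\"older's inequality for the measure $\sum_z\mu_z$ now gives
\[
\sum_z\mu_z[|A|\phi_2]\le\Gamma_kN^{-1/2}M^{2/P}N^{1-2/P}M^{P-2}.
\]
The sum over dyadic $N\le M$ is at most $\Gamma_kM^{P-3/2}$. With \eqref{ode} and \eqref{top}, this gives $(M^{3/2})'\le P^C$. Hence, for all values of $\lambda_\pm$,
\begin{equation}\label{kpz}
M(t)\le P^C(1+t)^{2/3}.
\end{equation}

\emph{Step 4: orthogonality between scales in the unbiased case.} Under $\mu_z$, the initial spins have density at most $4m_t(z)$. Put $\omega_t=\|m_t(0)\|_2^{2/P}\ge1$. For any function $Y$ of the initial spins,
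\begin{equation}\label{Yb}
\mu_z[|Y|^{P/2}]^{2/P}\lesssim\omega_t\|Y\|_P .
\end{equation}
We make two replacements in $\sum_z\kappa(z)\mu_z[A\phi_2(x)]$, using H\"older's inequality, \eqref{A4} and \eqref{Yb}. Replacing $A$ by $A^{(2)}$ costs at most $\Gamma_k\omega_tN^{-1}M^{P-2}$. Then replacing $\phi_2(x)$ by $\phi_2(x-z)$ costs at most $\Gamma_k\omega_tNM^{P-3}$. Summed over $N$, both errors are at most $\Gamma_k\omega_tM^{P-2}$.

By translation invariance, the sum of all remaining terms is $\mu_0[\mathcal A\phi_2]$, where
\[
\mathcal A=\sum_{N,i,z}\kappa(z)\,\theta_{-z}A^{(2)} .
\]
Scale $N$ contributes $O(k^22^{-k}/N)$ to the coefficient of $s_as_b$ in $\mathcal A$, and contributes nothing unless $|a|,|b|\le2kN$. So this coefficient is $O(k^32^{-k}/\max(|a|,|b|))$, and it vanishes unless $|a|,|b|\le kM$. Bonami's inequality gives
\[
\|\mathcal A\|_P\le P\|\mathcal A\|_2\le\Gamma_k(\log M)^{1/2}.
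\]
Using \eqref{Yb} once more, together with \eqref{ode} and \eqref{top} for $d=3$, we find
\[
(M^2)'\le P^C(\log M)^{1/2}\omega_t .
\]
Integrate, bounding $\log M$ by \eqref{kpz}. Jensen's inequality and \eqref{energy} give, for $t\ge20$,
\[
\frac{M(t)^2}t\le P^C(\log t)^{1/2}\Big(\frac{CM(t)^2}t\Big)^{1/P}.
\]
If $P\ge\log\log t$, it follows that $M(t)^2\le P^Ct(\log t)^{1/2}$.

In both regimes we have thus shown $\|Q_t-Vt\|_P\lesssim P^C\ell(t)$ for every $P\ge2$, provided $C_0$ is large enough. The same holds for $\bQ_t(0)$ by \eqref{barQ}. Markov's inequality, optimized over $P$, proves the proposition. \qed

\subsection{Proof of Proposition \ref{p:loc}}
By \eqref{deriv} and Proposition \ref{p:tail}, $\sum_{z\notin I}\E(D_zX)^2\le\ell(t)e_t(M)$. The Efron--Stein inequality gives the first claim.

An extra $+$ ring at $(z,s)$ has an effect only if $z$ is occupied. It then moves that particle to the next empty site. Let $\bQ$ be the flow from time $s$ to time $t$, started from the configuration with $z$ emptied. The ring changes $H(x,t)$ by
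\begin{equation}\label{ring}
-\one\{\bQ(z)\le x<\bQ(z+1)\}.
\end{equation}
By translation invariance, the probability of a change is at most $C\PP(\bQ_{t-s}(0)=x-z)$. Its sum over $z\notin I+Vs$ is at most $e_t(M)$. The $-$ clocks are treated by interchanging particles and holes. Integrating over $s$ and applying Poincar\'e's inequality gives the second claim. \qed

\subsection{Proof of Proposition \ref{p:bdry}}
Let $u^\pm(s)\in\{0,1\}$ indicate that adding $\pm1$ to $B$ on $[s,\infty)$ changes $F(B)$. By monotonicity, $u^\pm$ is nonincreasing, and it vanishes for $s>T$. For $s>0$, the event $A_s$ says that one of $u^\pm(s)$ equals $1$. For $s<0$, since $F$ commutes with adding constants, it says that one of them equals $0$.

Let $v(t)=\Var(F(B)-B(T-t))$. Mecke's formula gives
\[
v'(t)=2\,\E[u^+(T-t)+u^-(T-t)]-2
\]
for almost every $t$. By \eqref{var},
\[
\tilde v(t):=v(t)-2|t-T|=pq\big(\E|Q_t-L|-|Vt-L|\big)\ge0 .
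\]
Thus $\tilde v$ increases on $[0,T]$, decreases afterwards, and satisfies $|\tilde v'(T-s)|\ge2\PP(A_s)$. On each side of the origin, $\PP(A_s)$ decreases with $|s|$. So for $s\le T$ and $t=T-s/2$,
\[
|s|\,\PP(A_s)\le\tilde v(t)\le2pq\,\E\big(|Q_t-Vt|-V|s|/2\big)^+ .
\]
We may assume $|s|\ge\ell(L)$. Then $\ell(t)\lesssim\ell(L)(|s|/\ell(L))^{3/4}$, and Proposition \ref{p:tail} finishes the proof. \qed

\appendix
\section{Appendix}

\subsection{Proof of Lemmas \ref{l:burke} and \ref{l:sum}}
Feed the sites $1,\dots,N$ with independent Poisson streams of $+$ and $-$ signals, of rates $\alpha$ and $1/\alpha$. Compare this chain with its mirror image, in which signals move left and are fed in from the right. Label each transition by its sign and the bonds crossed, including signals that cross the whole system.

Each transition reverses a transition of the mirror chain. The two have equal stationary rates under the Bernoulli$(\rho)$ measure. For transitions that preserve the number of particles this is immediate. For the others it follows from
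\[
(1-\rho)\alpha=\rho\lambda_+,\qquad\rho/\alpha=(1-\rho)\lambda_- .
\]
The total transition rate in any configuration is also the same for the two chains. By Kelly's lemma \cite[Theorem 1.13]{Kel}, these two properties imply that the Bernoulli measure is stationary and that the mirror chain is the time reversal.

In particular, the output streams are independent Poisson processes with the input rates. The stationary systems on finite intervals are therefore consistent, and Kolmogorov's theorem gives the process on $\Z$. This proves Lemma \ref{l:burke}, except for the last assertion of (i).

Let $J=H(0,t)-H(0,0)$. Let $J_R$ be the same quantity when the signals entering site $-R+1$ during $[0,t]$ are suppressed. It depends only on the initial spins and later clocks in $(-R,0]$. We claim that
\begin{equation}\label{speed}
\|J-J_R\|_2=O(R^{-l})\qquad\text{for every }l,
\end{equation}
locally uniformly in $\rho$ and $t$.

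Suppressing one signal creates a single discrepancy, so it changes the number of signals through each bond by at most one. Let $k=\lfloor\epsilon\log R\rfloor$, with $\epsilon$ small. By the Poisson tail bound, outside an event of superpolynomially small probability, at most $k/2$ signals cross each bond of $[-R,0]$ in the stationary process. Then at most $k$ cross each bond in the modified process.

With probability at least $1-e^{-\sqrt R}$, the window contains a block of $2k$ sites that initially holds $k$ particles and has no clock rings in $[0,t]$. Such a block absorbs any $k$ signals, so the two processes agree to its right. Since $J$ and $J_R$ have bounded fourth moments, \eqref{speed} follows. This completes the proof of (i).

The expectation of $J_R$ at density $\rho$ is a polynomial in $\rho$. Its Taylor coefficient of order $d$ at $p$ is $(pq)^{-d}\sum_{|A|=d}\E[J_R\prod_{y\in A}(\eta_y(0)-p)]$. By \eqref{speed} and Bessel's inequality, these polynomials converge with all derivatives to $-j(\rho)t$, and the sums converge absolutely. This proves \eqref{sum} for $x=0$. The general case follows by translating and adding $H(x,0)-H(0,0)$.

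Finally, \eqref{deriv} gives $\PP(Q_t>R)=|\E D_{-R}J|\lesssim\|J-J_R\|_2$, so $Q_t$ has all moments. The case $d=1$, $x=0$ of \eqref{sum} reads $\E Q_t=Vt$. \qed

\subsection{Proof of Lemma \ref{l:var}}
Let $v(x)=\Var(H(x,t)-H(0,0))$. Subtracting $\eta_1(0)-p$ and using \eqref{deriv} gives
\[
v(x-1)-v(x)=pq\big(1-2\PP(Q_t\le x-1)\big).
\]
The function $pq\,\E|Q_t-x|$ satisfies the same recursion. At $x=0$ both equal $2t$, by Lemma \ref{l:burke}(ii) and $Q_t\ge0$. This proves \eqref{var}. Polarization gives
\[
2\Cov(J_t(0),J_t(z))=v(a+z)+v(a-z)-2pq|z|,
\]
which is \eqref{cov}.

By \eqref{cov}, $X_N=\sum_{z=1}^NJ_t(z)$ has variance at most $Npq\,\E(Q_t-a)^2$. Apply the Clark--Ocone bound to $X_N$, keeping only the $+$ clocks. By \eqref{ring}, the conditional mean effect of a ring at an occupied site $z$ at time $s$ tends to $-m_{t-s}(z)$ as $z$ recedes from the ends of $[1,N]$. Here $m_{t-s}$ is evaluated at $\eta(s)$ with $z$ emptied. Dividing by $N$ and applying Fatou's lemma gives
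\[
\lambda_+\frac pq\int_0^t\|m_s(0)\|_2^2\,ds\le pq\,\E(Q_t-a)^2 ,
\]
which proves \eqref{energy}. \qed

\begin{thebibliography}{99}\small
\bibitem{BaSe} M. Bal\'azs and T. Sepp\"al\"ainen, \emph{Exact connections between current fluctuations and the second class particle in a class of deposition models}, J. Stat. Phys. 127 (2007).
\bibitem{BFLS} G. T. Barkema, P. L. Ferrari, J. L. Lebowitz and H. Spohn, \emph{Kardar--Parisi--Zhang universality class and the anchored Toom interface}, Phys. Rev. E 90 (2014), 042116.
\bibitem{BS} R. Basu and X. Shen, \emph{Time correlations in KPZ models with diffusive initial conditions}, arXiv preprint, August 2023.
\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli, \emph{Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension}, arXiv:2501.00344.
\bibitem{CDK} N. Crawford, W. De Roeck and G. Kozma, \emph{The Toom interface via coupling}, arXiv:1501.04746.
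\bibitem{DLSS} B. Derrida, J. L. Lebowitz, E. R. Speer and H. Spohn, \emph{Dynamics of an anchored Toom interface}, J. Phys. A 24 (1991), 4805--4834.
\bibitem{DS} P. Devillard and H. Spohn, \emph{Universality class of interface growth with reflection symmetry}, J. Stat. Phys. 66 (1992).
\bibitem{Doy} B. Doyon, \emph{Diffusion and superdiffusion from hydrodynamic projections}, J. Stat. Phys. 186 (2022).
\bibitem{GJ} P. Gon\c{c}alves and M. Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{Kel} F. P. Kelly, \emph{Reversibility and Stochastic Networks}, Wiley, 1979.
\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{LP2} G. Last and M. Penrose, \emph{Martingale representation for Poisson processes with applications to minimal variance hedging}, Stochastic Process. Appl. 121 (2011).
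\bibitem{Mou} Q. Moulard, \emph{Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process}, arXiv:2610.18847.
\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.
\bibitem{PBMH} M. Paczuski, M. Barma, S. N. Majumdar and T. Hwa, \emph{Fluctuations of a nonequilibrium interface}, Phys. Rev. Lett. 69 (1992).
\bibitem{Qu} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. 45 (1992).
\bibitem{QVnote} J. Quastel and B. Valk\'o, \emph{A note on the diffusivity of finite-range asymmetric exclusion processes on $\Z$}, arXiv:0705.2416.
\bibitem{QV} J. Quastel and B. Valk\'o, \emph{Diffusivity of lattice gases}, Arch. Ration. Mech. Anal. 210 (2013); arXiv:1211.3716.
\end{thebibliography}

\end{document}
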